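\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Ad}{\mathbb A}
\newcommand{\Sy}{\mathbb S}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Nn}{\mathcal N}
\newcommand{\bG}{\mathbf G}
\newcommand{\nrd}{\operatorname{nrd}}
\newcommand{\trd}{\operatorname{trd}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\End}{\operatorname{End}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}

\title{Mass and zeros of Hecke eigenforms on compact Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Our aim is to prove that the zeros of holomorphic Hecke eigenforms on a compact Shimura curve over $\Q$ become uniformly distributed as the weight tends to infinity. No forms are excluded and no hypothesis on $L$-functions is made. The result (Theorem 2) follows from a more general one (Theorem 1): a joint eigenfunction of the Hecke operators puts a definite share of its mass in every open set, and this share is independent of the eigenfunction. Theorem 1 involves no differential equation. It therefore applies also to Hecke eigenfunctions on the round sphere and to forms of growing level.

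We begin by recalling the problem and what is known about it.

Let $X=\Gamma\backslash\mathbb H$ be an arithmetic surface and $f$ a holomorphic Hecke cusp form of weight $k$. The holomorphic version of the quantum unique ergodicity conjecture of Rudnick and Sarnak [RS] predicts that $y^k|f|^2$, suitably normalized, tends to the hyperbolic area as $k\to\infty$. Equidistribution of mass implies equidistribution of zeros, by an argument of Nonnenmacher--Voros [NV], Shiffman--Zelditch [SZ] and Rudnick [R]. For $\Gamma=SL_2(\Z)$ the conjecture was proved by Holowinsky and Soundararajan [HS]. Their result was extended to $GL_2$ over number fields in [M] and refined to small scales in [LMR].

When $X$ is compact neither of the two known methods is sufficient. The measure rigidity used by Lindenstrauss [L] for Maass forms requires invariance under the geodesic flow, which is not available in the weight aspect. In [HS], weak subconvexity handles $f$ unless $L(1,\operatorname{Sym}^2f)$ is unusually small, and the remaining forms are treated through their Fourier expansion at a cusp. Nelson [N] has reduced the compact case to a conjectural bound for Hecke eigenvalues along quadratic progressions; see also the survey [Sa]. As far as we know, it has been open whether the zeros equidistribute, and even whether the mass of a sequence of eigenforms can leave an open set.

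The situation on the sphere is similar. Equidistribution of Hecke spherical harmonics was conjectured in [BSS]. It is known along a subsequence of density one [BLL], and in full under the Lindel\"of hypothesis (see [SG]). The lower bounds of Dyatlov and Jin [DJ] concern Laplace eigenfunctions on hyperbolic surfaces and cover neither case.

We now state our results, leaving the precise definitions to \S1. Let $B$ be a quaternion division algebra over $\Q$, and let $X$ be the associated compact quotient of $\mathbb H$ or of $S^2$. Automorphic forms of all weights and levels are functions on the adelic quotient $Y$, which has a projection $\pi:Y\to X$. For all primes $p$ outside a finite set (the {\it good} primes) there is a Hecke operator $T_p$, acting on functions invariant under a compact group $K_p$.

\begin{theorem}
For each nonempty open set $U\subset X$ there are constants $L$ and $C$ with the following property. If $\varphi\in L^2(Y)$ is $K_p$-invariant for all good $p\le L$, and $\lambda_p$ are any complex numbers, then
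\[
\|\varphi\|_{L^2(Y)}\le C\,\|\varphi\|_{L^2(\pi^{-1}U)}
+C\sum_{p\le L,\ p\ \mathrm{good}}\|(T_p-\lambda_p)\varphi\|_{L^2(Y)} .
\]
\end{theorem}

In particular, every weak limit of the mass distributions of Hecke eigenforms on $X$ has full support.

\begin{theorem}
Let $X=\Gamma\backslash\mathbb H$ be the compact Shimura curve of an Eichler order. Let $f_j\neq0$ be holomorphic Hecke eigenforms on $X$ of even weights $k_j\to\infty$. Then for every $\phi\in C_c(\mathbb H)$,
\[
\lim_{j\to\infty}\frac1{k_j}\sum_{z\in\mathbb H}\operatorname{ord}_z(f_j)\,\phi(z)
=\frac1{4\pi}\int_{\mathbb H}\phi\,\frac{dx\,dy}{y^2}.
\]
\end{theorem}

We do not prove that the mass itself equidistributes, and our proof gives no explicit values for $L$ and $C$.

One step of the proof resembles an argument in Zelditch's paper [Z]. There, extremality of the limit state, in the form of uniqueness of the vacuum, forces the time average of an observable to equal its space average, up to an operator of small normalized Hilbert--Schmidt norm. The Schwarz inequality then shows that the exceptional states have density zero. We use Hecke averages in place of time averages, and we take as observable {\it the projection onto the exceptional states itself}.

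More precisely, fix an open set $\Omega$ and consider a Hecke orbit out to squarefree radius $N$. The exceptional states are the functions that satisfy the linear conditions imposed on an eigenfunction by vanishing on $\Omega$. Let $\delta_N$ be their mean relative dimension. Applying Hecke averaging once for each prime factor of $N$ gives
\[
\delta_N\le C\exp\Big(-4\sum_{p|N}\frac1{p+1}\Big).\tag{0.1}
\]
Like any quantum ergodicity theorem, this says only that exceptions are rare. The second half of the proof shows that one exception produces many. If the mass of a sequence of eigenforms leaves an open set, then translates of these forms by the real group give exceptional states with many different supports. For suitable $\Omega$ we obtain
\[
\delta_N\ge c/\log L\tag{0.2}
\]
for at least half of the products $N$ of good primes in a range $[q,L]$. Since $\sum_{p\le L}1/p\sim\log\log L$, the two bounds are incompatible.

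Some ingredients are adapted from earlier work. Passing from a subspace to its projection in order to use a spectral gap is the device of Lubotzky and Zelmanov [LZ]. Touching a support with a ball is the classical step in Holmgren's uniqueness theorem. Lemma 2.8 is a standard property of sets of positive reach [F]. The repulsion of rational points in Lemma 2.9 is familiar from [BL] and [KM].

\section{Quaternionic Hecke systems}

In this section we fix notation and prove the two averaging lemmas that take the place of the mean ergodic theorem. For the arithmetic of quaternion algebras we refer to [V].

Let $B$ be a quaternion division algebra over $\Q$, with reduced norm $\nrd$ and trace $\trd$. We treat two cases together:

(a) $B$ is indefinite, $\Oo\subset B$ is an Eichler order (for instance a maximal order), and $\Sy=\mathbb H$;

(b) $B$ is the algebra of Hamilton quaternions, $\Oo$ is the Hurwitz order, and $\Sy=S^2$.

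Write $B^1$ and $\Gamma=\Oo^1$ for the elements of norm one. The group $G=B^1(\R)/\pm1$ acts simply transitively on the unit tangent bundle of $\Sy$. Let $K_\infty\subset G$ be the stabilizer of a point $o\in\Sy$. The quotient $X=\Gamma\backslash\Sy$ is compact and connected.

Let $\bG=PB^\times$ and $Y=\bG(\Q)\backslash\bG(\Ad)$, with its invariant probability measure $dx$. Let $K_p$ be the image of $\Oo_p^\times$ in $\bG(\Q_p)$, and put $K=\prod_pK_p$. In both cases $\nrd\Oo_p^\times=\Z_p^\times$ for all $p$, and $\bG(\Ad)=\bG(\Q)GK$. Hence $Y/K_\infty K=X$. The projection $\pi:Y\to X$ carries $dx$ to the normalized area $|\cdot|$. Functions on $X$ will be regarded as functions on $Y$ and on $\Sy$.

A prime $p$ is {\it good} if $\Oo_p\simeq M_2(\Z_p)$. Then $\bG(\Q_p)/K_p$ is the vertex set of a $(p+1)$-regular tree. Let $S_p$ be the set of neighbors of the base vertex. On $K_p$-invariant functions we put
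\[
T_p\varphi(x)=\sum_{y\in S_p}\varphi(xy),\qquad \bar T_p=T_p/(p+1).
\]
An integer $d\ge1$ is {\it good} if it is a product of distinct good primes. For such $d$ let
\[
S_d=\prod_{p|d}S_p,\qquad \psi(d)=\#S_d=\prod_{p|d}(p+1),\qquad T_d=\prod_{p|d}T_p .
\]
The group $K$ acts transitively on $S_d$, and unitarily on $\Hh_d=\ell^2(S_d)$ by a representation $\varrho$. On $\End\Hh_d$ we use the normalized trace $\tau=\operatorname{Tr}/\psi(d)$ and the norm $\|A\|_2=\tau(A^*A)^{1/2}$.

Let $L^2_0(Y)$ be the orthogonal complement of the functions $\chi\circ\nrd$, where $\chi$ runs over the idele class characters of $\Q$ with $\chi^2=1$. The one deep result we need follows from the Jacquet--Langlands correspondence [JL] and the bound of Gelbart and Jacquet [GJ] on Satake parameters:
\[
\|\bar T_p\varphi\|\le 2p^{-1/4}\|\varphi\|\qquad(p\text{ good},\ \varphi\in L^2_0(Y)\ K_p\text{-invariant}).\tag{1.1}
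\]

Call a bounded measurable map $A:Y\to\End\Hh_d$ {\it equivariant} if $A(xk)=\varrho(k)^{-1}A(x)\varrho(k)$ for $k\in K$. Its space average $\bar A=\int A(x)\,dx$ then commutes with $\varrho(K)$. The next lemma is the analogue of [Z, Theorem 2].

\subsection*{(1.2) Lemma} {\it If $A$ is equivariant and $p\nmid d$ is good, then}
\[
\int\|\bar T_pA(x)-\bar A\|_2^2\,dx\le4p^{-1/2}\int\|A(x)\|_2^2\,dx .
\]

\begin{proof}
The matrix entry $x\mapsto A(x)(g,g')$ is invariant under the stabilizer $K(g,g')\subset K$ of $g$ and $g'$. This group contains $K_\ell$ for every prime $\ell\nmid d$. For $\ell|d$ it contains a conjugate of the diagonal subgroup of $PGL_2(\Z_\ell)$. So the reduced norms of its elements fill $\hat\Z^\times$. A nontrivial $\chi$ with $\chi^2=1$ is nontrivial on $\hat\Z^\times$, because $\Ad^\times=\Q^\times\R_{>0}\hat\Z^\times$. Hence the entry minus its mean lies in $L^2_0(Y)$. Apply (1.1) and sum over the entries.
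\end{proof}

\subsection*{(1.3) Lemma} {\it Let $a$ be a real function on $X$ with mean zero and $|a|\le1$. If all prime factors of $d$ are at least $q$, and $g\ne g'$ lie in $S_d$, then}
\[
\Big|\int a(xg)\,a(xg')\,dx\Big|\le6q^{-1/2}.
\]

\begin{proof}
Let $e>1$ be the product of the primes at which $g$ and $g'$ differ. Translate $g$ to the base vertex and average over $K$. The integral becomes $\langle\prod_{p|e}Q_p\,a,a\rangle$, where $Q_p=((p+1)\bar T_p^2-1)/p$ is the average over the vertices at distance two. We have $a\in L_0^2(Y)$. On that space $Q_p$ has norm at most $\min(1,6p^{-1/2})$, by (1.1).
\end{proof}

We can now define the exceptional states. For $e|d$ and $g'\in S_e$, we say that $g\in S_d$ lies {\it over} $g'$ if it has the same components at the primes dividing $e$.

\subsection*{(1.4) Definition} For an open set $\Omega\subset X$, a good $d$ and $x\in Y$, let $E_d(x,\Omega)$ be the space of $F\in\Hh_d$ such that
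\[
\sum_{g\text{ over }g'}F(g)=0\qquad\text{whenever } e|d,\ g'\in S_e,\ \pi(xg')\in\Omega .
\]
Put $\delta_d(\Omega)=\psi(d)^{-1}\int\dim E_d(x,\Omega)\,dx$.
\medskip

The case $e=d$ says that $F(g)=0$ when $\pi(xg)\in\Omega$. The definition is motivated by the identity
\[
\sum_{g\text{ over }g'}\varphi(xg)=(T_{d/e}\varphi)(xg').\tag{1.5}
\]
It shows that if a Hecke eigenfunction $\varphi$ vanished on $\pi^{-1}\Omega$, then $g\mapsto\varphi(xg)$ would lie in $E_d(x,\Omega)$. Note that $E_d$ does not depend on the eigenvalues.

\subsection*{(1.6) Definition} A closed set $Z\subset X$ is {\it saturated} if, for every good $d$, every $x\in Y$ and every $g\in S_d$ with $\pi(xg)\in Z$, there is $F\in E_d(x,X\setminus Z)$ with $F(g)\neq0$.

\section{Unique continuation theorems}

This section contains the proof of Theorem 1. We prove (0.1), then (0.2), and deduce that the only saturated sets are $\emptyset$ and $X$. The theorem will follow because the support of a limit measure is saturated.

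\subsection*{(2.1) Proposition} {\it For each nonempty open $\Omega\subset X$ there are $q$ and $C$ such that \rm{(0.1)} \it holds for $\delta_N(\Omega)$ whenever $N$ is good and has no prime factor below $q$.}

\begin{proof}
Let $u=|\Omega|>0$, and choose $q$ so that $\kappa:=2q^{-1/4}\le u/24$. We drop $\Omega$ from the notation. Let $dp$ be good, with $p$ prime and no prime factor below $q$. We compare $\delta_{dp}$ with $\delta:=\delta_d$. Put
\[
\Sigma(x)=\sum_{y\in S_p}E_d(xy)\subset\Hh_d,\qquad \sigma=\psi(d)^{-1}\int\dim\Sigma(x)\,dx .
\]
By invariance of $dx$ we have $\sigma\ge\delta$.

Write an element of $\Hh_{dp}$ as $(F_y)_{y\in S_p}$ with $F_y\in\Hh_d$. The conditions of Definition 1.4 with $p|e$ say that $F_y\in E_d(xy)$ for each $y$. Those with $p\nmid e$ say that $\sum_yF_y\in E_d(x)$. So $E_{dp}(x)$ is the kernel of the summation map
\[
\bigoplus_yE_d(xy)\to\Hh_d/E_d(x),
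\]
whose rank is at least $\dim\Sigma(x)-\dim E_d(x)$. Integrating over $x$ gives
\[
\delta_{dp}\le\delta-\frac{\sigma-\delta}{p+1}.\tag{2.2}
\]

To bound $\sigma$ from below, let $P(x)$ and $\Pi(x)$ be the orthogonal projections onto $E_d(x)$ and $\Sigma(x)$. Both are equivariant. Put $R=\bar\Pi$, so that $0\le R\le1$ and $\tau(R)=\sigma$. For $y\in S_p$ we have $P(xy)\Pi(x)=P(xy)$. Therefore $\delta=\int\tau(\bar T_pP(x)\,\Pi(x))\,dx$. By Lemma 1.2 and the Schwarz inequality, we may replace the Hecke average by the space average at a small cost:
\[
\beta:=\tau\big(\bar P(1-R)\big)=\int\tau\big((\bar T_pP-\bar P)\,\Pi\big)\,dx\le\kappa\sqrt{\delta\sigma}.\tag{2.3}
\]
Let $D(x)$ be multiplication by $g\mapsto1_\Omega(xg)$ on $\Hh_d$. It is a projection with $DP=0$ and $\bar D=u$. We use this in two ways.

First, $P\le1-D$ gives $\bar P\le1-u$. Thus
\[
\delta=\tau(\bar PR)+\beta\le(1-u+\kappa)\sigma\le(1-u/2)\sigma ,
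\]
and so
\[
\sigma\ge(1+u/2)\,\delta .\tag{2.4}
\]

Second, $DRP=-D(1-R)P$. Hence
\[
\int\tau(PRDR)\,dx=\int\|DRP\|_2^2\,dx\le\tau\big(\bar P(1-R)^2\big)\le\beta .
\]
Write $D=u+a$, where $a(x)$ is multiplication by $a(xg)=1_\Omega(xg)-u$. Since $R^2\ge2R-1$, we have $\tau(\bar PR^2)\ge\delta-2\beta$. By the Schwarz inequality,
\[
u\delta\le3\beta+\sqrt\delta\,\Big(\int\|Ra(x)R\|_2^2\,dx\Big)^{1/2}.
\]
The last integral equals
\[
\frac1{\psi(d)}\sum_{g,g'}|R^2(g,g')|^2\int a(xg)\,a(xg')\,dx .
\]
As $R$ commutes with the transitive group $K$, every diagonal entry of $R^2$ equals $\tau(R^2)\le\sigma$. So the terms with $g=g'$ contribute at most $\sigma^2$. By Lemma 1.3, the others contribute at most $6q^{-1/2}\tau(R^4)\le4\kappa^2\sigma$. With (2.3) this yields, if $\delta>0$,
\[
u\sqrt\delta\le\sigma+5\kappa\sqrt\sigma .
\]
If $\sigma<5\delta$, it follows that $u\le5\sqrt\delta+12\kappa$, and hence that $\delta\ge u^2/100$. We have shown:
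\[
\sigma\ge5\delta\qquad\text{if }\delta<u^2/100.\tag{2.5}
\]

Now adjoin the prime factors of $N$ one at a time, starting from $\delta_1\le1$. By (2.2) and (2.4), each step multiplies $\delta$ by at most $1-u/(2p+2)$. So $\delta<u^2/100$ once the sum of $1/(p+1)$ over the adjoined primes exceeds a constant depending only on $u$. From then on, by (2.2) and (2.5), each step multiplies $\delta$ by at most $1-4/(p+1)$.
\end{proof}

We turn to the lower bound. Until the end of Proposition 2.11, $Z$ is a saturated set different from $\emptyset$ and $X$, and constants may depend on $Z$. Let $h=\dist(\cdot,Z)$. On $\Sy$ this is the distance to the preimage of $Z$. Fix $r_0$ with $0<r_0<\min(1,\max h)$, and put
\[
\Omega=\{h>r_0\},\qquad W=\{r_0/2\le h\le r_0\}.
\]
Then $\Omega$ is open and nonempty. Since $X$ is connected, $|W|>0$.

\subsection*{(2.6) Lemma} {\it For good $N$ and $x\in Y$, the dimension of $E_N(x,\Omega)$ is at least the number of distinct values taken by $h(xg)$, as $g$ runs over the elements of $S_N$ with $\pi(xg)\in W$.}

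\begin{proof}
Let $g\in S_N$ and $r=h(xg)\le r_0$. There is $s\in G$ with $\dist(so,o)=r$ and $\pi(xgs)\in Z$. The element $s$ commutes with $\bG(\Q_p)$ for every $p$. By saturation at the point $xs$, there is $F_g\in E_N(xs,X\setminus Z)$ with $F_g(g)\ne0$.

Let $e|N$ and $g'\in S_e$. Right translation by $s$ moves the projection of every point by at most $r$, so
\[
h(xg')>r\quad\Longrightarrow\quad h(xsg')\ge h(xg')-r>0 .\tag{2.7}
\]
Hence $F_g\in E_N(x,\Omega)$. Moreover $F_g(g')=0$ for all $g'\in S_N$ with $h(xg')>r$. Choose one $g$ for each value of $r$. The resulting functions $F_g$ form a triangular system, and so are linearly independent.
\end{proof}

We must therefore bound the number of coincidences $h(xg)=h(xg')$, knowing nothing about the regularity of $Z$. Fix a relatively compact fundamental domain $\mathcal F$ for $\Gamma$ in $\Sy$. For $r\in[r_0/2,r_0]$, let $\Nn_r$ be the set of vectors $\dot c(r)$, where $c:[0,r]\to\Sy$ is a unit speed geodesic with $h(c(t))=t$ for all $t$ and $c(r)\in\mathcal F$.

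\subsection*{(2.8) Lemma} {\it For $0<\eta\le1$, an $\eta$-separated subset of $\Nn_r$ has at most $C/\eta$ elements, uniformly in $r$.}

\begin{proof}
The geodesic flow for bounded times is bi-Lipschitz on compact sets. So it suffices to treat the vectors $\dot c(r/2)$. Put $m=c(r/2)$. For all $z$,
\[
r-\dist(z,c(r))\le h(z)\le\dist(z,c(0)).
\]
Near $m$ both bounds are smooth, with uniformly bounded second derivatives. At $m$ they have the same value $r/2$ and the same differential $\xi_m$, the unit covector dual to $\dot c(r/2)$. In local coordinates we therefore have
\[
|h(z)-r/2-\xi_m\cdot(z-m)|\le C|z-m|^2 .
\]
Let $m'$ be a second such midpoint in the same small coordinate disc. Taking $z=m'$ gives
\[
|\xi_m\cdot(m'-m)|\le C|m'-m|^2.
\]
Comparing the expansions about $m$ and $m'$ on the disc $|z-m|\le|m'-m|$ gives
\[
|\xi_m-\xi_{m'}|\le C|m-m'|.
\]
Thus, in a disc of small fixed radius, all the $\xi_m$ are close to one covector $\xi$, and all the chords $m'-m$ are nearly parallel to $\ker\xi$. The map sending $(m,\xi_m)$ to the projection of $m$ on the line $\ker\xi$ is then bi-Lipschitz onto its image. A bounded number of such discs contain all the midpoints.
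\end{proof}

For good $d$, let $\Lambda_d\subset B^1$ be the set of $\alpha/d$, where $\alpha\in\Oo$, $\nrd\alpha=d^2$, and $\alpha\notin p\Oo$ for $p|d$. These sets are pairwise disjoint. Consider the $d\psi(d)$ vertices $g$ that are at distance two from the base vertex at each $p|d$, and equal to it at the other primes. Since $\bG(\Ad)=\bG(\Q)GK$, if $\pi(x)=\Gamma z$ then the corresponding points $\pi(xg)$ are the points $\Gamma\gamma z$ with $\gamma\in\Gamma\backslash\Lambda_d$, counted with multiplicity. Define
\[
n(d)=\int_W\#\{\gamma\in\Gamma\backslash\Lambda_d:\ h(\gamma z)=h(z)\}\,dz ,
\]
where $dz$ is the normalized area.

\subsection*{(2.9) Lemma} {\it For $H\ge1$ we have $\sum_{d\le H}n(d)\le CH$.}

\begin{proof}
The gradient of a Lipschitz function vanishes almost everywhere on its zero set. We apply this to $h\circ\gamma-h$ for each of the countably many $\gamma\in B^1$. For almost every $z$, then, $h$ is differentiable at all points $\gamma z$, and
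\[
h(\gamma z)=h(z)\quad\Longrightarrow\quad\gamma_*\nabla h(z)=\nabla h(\gamma z).
\]
Fix such a point $z\in\mathcal F$ with $r=h(z)\in[r_0/2,r_0]$. Represent each coset counted in $n(d)$, $d\le H$, by an element $\gamma$ with $\gamma z\in\mathcal F$. These elements lie in a fixed compact subset of $B^1(\R)$. At a point of differentiability where $h>0$, the gradient of $h$ is the velocity of the shortest geodesic from the preimage of $Z$. So all the vectors $\gamma_*\nabla h(z)$ lie in $\Nn_r$.

Let $\gamma\in\Lambda_d$ and $\gamma'\in\Lambda_{d'}$ be two different representatives. Then $\gamma\pm\gamma'\neq0$. Since $B$ is a division algebra,
\[
0\ne\nrd(\gamma\pm\gamma')=2\pm\trd(\gamma\bar\gamma')\in(dd')^{-1}\Z .
\]
As $\nrd$ is a quadratic form, $|\gamma\pm\gamma'|\ge c/H$ in any fixed norm on $B\otimes\R$. The group $G$ acts simply transitively on unit vectors, so the vectors $\gamma_*\nabla h(z)$ are $c'/H$-separated. By Lemma 2.8 there are at most $CH$ of them. Now integrate in $z$.
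\end{proof}

\subsection*{(2.10) Lemma} {\it For every good $N$,}
\[
\delta_N(\Omega)\ge|W|^2\Big(\sum_{d|N}\frac{n(d)}d\Big)^{-1}.
\]

\begin{proof}
Let $A_1(x)$ be the number of $g\in S_N$ with $\pi(xg)\in W$. Let $A_2(x)$ be the number of ordered pairs $(g,g')$ of such elements with $h(xg)=h(xg')$, including the pairs $g=g'$. By Lemma 2.6 and the Schwarz inequality, $A_1(x)^2\le A_2(x)\dim E_N(x,\Omega)$. A second use of the Schwarz inequality gives
\[
\big(|W|\psi(N)\big)^2=\Big(\int A_1\Big)^2\le\psi(N)\,\delta_N(\Omega)\int A_2 .
\]
Given $g$ and $d|N$, exactly $d$ elements $g'$ differ from $g$ at precisely the primes dividing $d$. Translate $g$ to the base vertex. Then $g'$ becomes one of the $d\psi(d)$ vertices described before Lemma 2.9, and $K$ permutes these transitively. So each such pair contributes $n(d)/(d\psi(d))$ to $\int A_2$. Hence
\[
\int A_2=\psi(N)\sum_{d|N}\frac{n(d)}{\psi(d)}\le\psi(N)\sum_{d|N}\frac{n(d)}d .\qedhere
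\]
\end{proof}

\subsection*{(2.11) Proposition} {\it The only saturated subsets of $X$ are $\emptyset$ and $X$.}

\begin{proof}
Suppose that $Z$ is another one. Let $\Omega$ be as above, and let $q$ be given by Proposition 2.1. For large $L$, form a random product $N$ by including each good prime in $[q,L]$ independently with probability $1/2$.

Suppose that $d\in[2^j,2^{j+1})$ is a product of distinct primes in $[q,L]$. It has at least $j\log2/\log L$ prime factors, so it divides $N$ with probability at most $2^{-j\log2/\log L}$. By Lemma 2.9, the sum of $n(d)/d$ over each dyadic range is bounded. Therefore
\[
\mathbb E\sum_{d|N}\frac{n(d)}d\le C\sum_{j\ge0}2^{-j\log2/\log L}\le C'\log L .
\]
By Markov's inequality and Lemma 2.10, the bound (0.2) holds with probability at least $1/2$, with $c>0$ independent of $L$.

On the other hand, $\sum_{p|N}1/(p+1)$ has bounded variance, and by Mertens' theorem its mean is $\frac12\log\log L+O(1)$. It thus exceeds $\frac13\log\log L$ with probability tending to one. For large $L$ some $N$ has both properties. By Proposition 2.1,
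\[
c\,(\log L)^{-1}\le\delta_N(\Omega)\le C(\log L)^{-4/3},
\]
which is false for large $L$.
\end{proof}

\subsection*{Proof of Theorem 1}
Suppose that the theorem fails for $U$. Taking $L=C=j$, we find unit vectors $\varphi_j$ and numbers $\lambda_{p,j}$ with the following properties. We have $\|\varphi_j\|_{L^2(\pi^{-1}U)}\to0$. For each good $p$, the function $\varphi_j$ is $K_p$-invariant for large $j$, and $\|(T_p-\lambda_{p,j})\varphi_j\|\to0$.

Since $\|T_p\|\le p+1$, the numbers $\lambda_{p,j}$ are bounded in $j$. It follows that, for each good $e$, there are numbers $\lambda_{e,j}$, bounded in $j$, with
\[
\|(T_e-\lambda_{e,j})\varphi_j\|\to0.\tag{2.12}
\]
Pass to a subsequence along which the measures $\mu_j=\pi_*(|\varphi_j|^2dx)$ converge weakly to a probability measure $\mu$. Its support $Z$ is nonempty and disjoint from $U$. By Proposition 2.11, it suffices to show that $Z$ is saturated.

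Let $g_0\in S_d$ with $z_0=\pi(xg_0)\in Z$, and suppose that every $F\in E_d(x,X\setminus Z)$ vanishes at $g_0$. Then evaluation at $g_0$ is a linear combination of the functionals that define this space. That is, there are finitely many $c_i\in\C$, $e_i|d$ and $g_i\in S_{e_i}$, with $z_i=\pi(xg_i)\notin Z$, such that
\[
F(g_0)=\sum_ic_i\sum_{g\text{ over }g_i}F(g)\qquad\text{for all }F\in\Hh_d .
\]
Apply this to $F(g)=\varphi_j(x'g)$, where now $x'\in Y$ is arbitrary. By (1.5) and (2.12),
\[
\varphi_j(x'g_0)=\sum_ic_i\,\lambda_{d/e_i,j}\,\varphi_j(x'g_i)+o(1)\qquad\text{in }L^2(Y,dx').\tag{2.13}
\]

Let $\Delta_i\subset X$ be the open disc of radius $\rho$ about $z_i$. Choose $\rho$ so small that $\bar\Delta_i\cap Z=\emptyset$ for $i\neq0$. Let $K'$ be the kernel of the action of $K$ on $S_d$, and put
\[
\mathcal V=\{xsk:\ s\in G,\ \dist(so,o)<\rho,\ k\in K'\}.
\]
Choose representatives of the $g_i$ in $\prod_{p|d}\bG(\Q_p)$. Then $\mathcal Vg_i\subset\pi^{-1}\Delta_i$. Also, $\pi^{-1}\Delta_0$ is covered by finitely many translates of $\mathcal Vg_0$ under $\prod_{p|d}K_p$, and this group leaves $\varphi_j$ invariant. Taking $L^2$ norms over $\mathcal V$ in (2.13), we obtain
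\[
\mu_j(\Delta_0)\le C\sum_{i\ne0}\mu_j(\Delta_i)+o(1)\longrightarrow0 .
\]
So $\mu(\Delta_0)=0$, which contradicts $z_0\in Z$. Hence $Z$ is saturated. \qed

\section{Examples: zeros, spherical harmonics, growing level}

We give three applications of Theorem 1. In each of them the function $\varphi$ is an exact eigenfunction, so that the sum over $p$ vanishes.
\medskip

\noindent(A) {\it Holomorphic forms on a compact Shimura curve.}
\smallskip

We are in case (a) of \S1. A holomorphic form $f$ of even weight $k$ for $\Gamma$ lifts to a $K$-invariant function $\varphi$ on $Y$, with $|\varphi|^2=y^k|f|^2$. On such lifts the $T_p$ agree with the classical Hecke operators up to scalar factors. Hence:

\subsection*{(3.1) Corollary} {\it For each nonempty open $U\subset X$ there is $c_U>0$ such that every holomorphic Hecke eigenform $f$, of any even weight $k$, satisfies}
\[
\int_Uy^k|f|^2\,\frac{dx\,dy}{y^2}\ge c_U\int_Xy^k|f|^2\,\frac{dx\,dy}{y^2}.
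\]

The passage from this bound to the zeros follows [SZ] and [R]. It uses a compactness theorem for subharmonic functions [H\"o, Theorem 4.1.9]. Let $v_j$ be subharmonic on a connected open set, locally uniformly bounded above, and not tending to $-\infty$ locally uniformly. Then a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $v$. Along this subsequence,
\[
\limsup_j\,\sup_{\mathcal K}(v_j-w)\le\sup_{\mathcal K}(v-w)\tag{3.2}
\]
for every compact set $\mathcal K$ and every continuous $w$.

\subsection*{Proof of Theorem 2}
Normalize $f_j$ in $L^2(X)$. Put $v_j=k_j^{-1}\log|f_j|$ and $w=-\frac12\log y$. The mean value inequality on Euclidean discs of radius $1/k_j$ gives $y^{k_j/2}|f_j|\le Ck_j$ on compact sets. Thus $v_j\le w+o(1)$ locally uniformly. By Corollary 3.1, on each closed disc $\mathcal K\subset\mathbb H$ we have
\[
\sup_{\mathcal K}(v_j-w)\ge-C_{\mathcal K}/k_j .
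\]
So every subsequence has a further subsequence that converges in $L^1_{\rm loc}$ to a subharmonic function $v$, with $v\le w$ almost everywhere. By (3.2), $\sup_{\mathcal K}(v-w)\ge0$ for every closed disc. Since $v-w$ is upper semicontinuous, it follows that $v\ge w$ everywhere. Therefore $v_j\to w$ in $L^1_{\rm loc}$ along the whole sequence.

Applying $\partial_x^2+\partial_y^2$ gives
\[
\frac{2\pi}{k_j}\sum_z\operatorname{ord}_z(f_j)\,\delta_z\longrightarrow\frac{dx\,dy}{2y^2}
\]
as distributions. These are positive measures, so the convergence also holds against functions in $C_c(\mathbb H)$. \qed
\medskip

\noindent(B) {\it Hecke spherical harmonics.}
\smallskip

We are now in case (b). The group $\Gamma$ acts on $S^2$ as the group of rotations of a tetrahedron. For odd $p$, the operator $T_p$ sums a $\Gamma$-invariant function over the $p+1$ classes of rotations given by Hurwitz quaternions of norm $p$. These operators commute with the Laplacian, and their joint eigenfunctions are the harmonics studied in [BSS]. Since $\Gamma$ is finite, Theorem 1 gives:

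\subsection*{(3.3) Corollary} {\it For each nonempty open $U\subset S^2$ there is $c_U>0$ such that $\int_U|\Phi|^2\ge c_U\int_{S^2}|\Phi|^2$ for every $\Gamma$-invariant spherical harmonic $\Phi$, of any degree, that is an eigenfunction of the $T_p$ for odd $p$.}
\medskip

No such bound holds for general spherical harmonics, which can concentrate on a great circle.
\medskip

\noindent(C) {\it Growing level.}
\smallskip

Return to case (a). For a good prime $\ell$, let $X_\ell\to X$ be the covering defined by an Eichler suborder of index $\ell$ in $\Oo$. A form on $X_\ell$ lifts to a function on $Y$ that is $K_p$-invariant for every $p\ne\ell$. So Theorem 1 applies as soon as $\ell>L$:

\subsection*{(3.4) Corollary} {\it For each nonempty open $U\subset X$ there are $\ell_U$ and $c_U>0$ with the following property. If $\ell>\ell_U$, then every Hecke eigenform on $X_\ell$, holomorphic or Maass, has at least the proportion $c_U$ of its mass above $U$. The constants do not depend on the weight or on the Laplace eigenvalue.}

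\end{document}
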